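\documentclass[a4paper]{amsart}
\usepackage{enumerate}
\usepackage{amssymb,amsmath,mathrsfs,hyperref}

\newtheorem*{mainproblem}{Problem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Lie}{\mathscr{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\NN}{\mathcal{N}}

\begin{document}
\title{On the existence of stable Hamiltonian structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Hamiltonian structure on a closed manifold can be deformed, within its cohomology class, into a stable one with nondegenerate Reeb flow. This was known in dimension three and, in higher dimensions, for rational classes. The proof shows that every closed contact manifold carries a single Reeb flow for which the whole second real cohomology is basic. As an application, every weak symplectic filling becomes a stable filling after attaching a collar, with no perturbation of the cohomology class of the symplectic form.
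\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{Hamiltonian structure} on an oriented manifold $M^{2n+1}$ is a closed two-form $\omega$ such that $\omega^n$ vanishes nowhere; it is what a symplectic form induces on a hypersurface. It is called \emph{stable} if there is a one-form $\lambda$ with
\[
\lambda\wedge\omega^n>0,\qquad \ker\omega\subset\ker\dd\lambda .
\]
Stability goes back to Hofer and Zehnder \cite{HZ}, and it is the hypothesis under which the compactness theorem of symplectic field theory is proved \cite{BEHWZ}.

Hamiltonian structures obey an $h$-principle \cite{McDuff}. Stability, on the other hand, is a dynamical condition, which in general is neither open nor dense \cite{CFP,CG}. The first question about the topology of stable structures, whose study was begun by Cieliebak and Volkov \cite{CV}, is therefore the following:

\begin{mainproblem}
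Given a Hamiltonian structure $\omega_0$ on a closed manifold, find a path of Hamiltonian structures $\omega_t$, all in the cohomology class of $\omega_0$, such that $\omega_1$ is stable.
\end{mainproblem}

In dimension three the Problem was solved in \cite{CV} (see also \cite{NW}). In higher dimensions, the case $[\omega_0]=0$ follows from the existence of contact structures, due to Borman, Eliashberg and Murphy \cite{BEM}. Massot, Niederkr\"uger and Wendl \cite[Section 2]{MNW} showed that, given a closed contact manifold and a \emph{rational} class of degree two, there is a stable Hamiltonian structure in that class which is stabilized by a nondegenerate contact form. Together with \cite{BEM}, this settles the Problem for real multiples of rational classes. These form a set of measure zero as soon as $b_2(M)\geq 2$, and to our knowledge the remaining classes have not been treated. We solve the Problem in general (the complete statement is in Section \ref{sec:main}):

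\begin{maintheorem}
On a closed oriented manifold of any odd dimension $\geq 3$, every Hamiltonian structure is homotopic, within its cohomology class, to one which is stabilized by a nondegenerate contact form.
\end{maintheorem}

The theorem rests on a statement about Reeb flows. A closed two-form is \emph{basic} for a flow if its contraction with the generating vector field vanishes.

\begin{theorem*}[Basic classes]
Every closed cooriented contact manifold $(M,\xi)$ has a nondegenerate contact form such that every class in $H^2(M;\R)$ has a representative which is basic for the Reeb flow.
\end{theorem*}

The proof in \cite{MNW} makes one rational class basic, by making the Reeb flow tangent to a nested sequence of contact divisors dual to it. Different classes lead to different flows, so the results cannot be added. We keep the idea of using contact divisors, but work with a normal crossing configuration which represents all of $H^2(M;\R)$, and we normalize the flow along all of its strata at once. In symplectic geometry, the use of several divisors for an irrational class is due to Opshtein \cite{Opshtein}.

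The paper is arranged as follows.
\vspace*{0.2cm}

\noindent\underline{Section \ref{sec:conventions}} fixes the terminology and states the results that we quote. References of the form \S\,$k$ point to its items.
\vspace*{0.2cm}

\noindent\underline{Section \ref{sec:divisors}} constructs the configuration of divisors, and a compatible system of tubular neighborhoods of its strata.
\vspace*{0.2cm}

\noindent\underline{Section \ref{sec:controlled}} introduces \emph{controlled} contact forms, whose Reeb flow rotates each tube at constant speed. We show that such flows preserve connections on circle bundles, and we describe their closed orbits.
\vspace*{0.2cm}

\noindent\underline{Section \ref{sec:main}} proves that control can be extended from one stratum to the next, and deduces both theorems above.
\vspace*{0.2cm}

\noindent\underline{Section \ref{sec:fillings}} applies this to symplectic fillings:

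\begin{theorem*}[Weak fillings are stable]
Every weak symplectic filling of a closed contact manifold becomes a stable filling after attaching a collar to its boundary.
\end{theorem*}

\noindent In \cite{MNW}, the equivalence of weak and stable fillability is obtained after perturbing the class of the symplectic form to one that is rational on the boundary. Here the class does not change.
\vspace*{0.2cm}

\noindent\underline{Section \ref{sec:further}} comments on dimension three, on other degrees, and on what remains open.

\section{Conventions and notation}\label{sec:conventions}

\begin{enumerate}[\S 1. ]
\item All objects are smooth, and $M$ is a closed oriented manifold of dimension $2n+1\geq 3$. A statement holds \emph{near} a closed set if it holds on some neighborhood of it. Such neighborhoods are shrunk without comment.

\item\label{it:contact} A \emph{contact form} on $M$ satisfies $\alpha\wedge(\dd\alpha)^n>0$. Its \emph{Reeb field} is the unique vector field $R$ with $\alpha(R)=1$ and $\Lie_R\alpha=0$. The \emph{period} of a closed orbit is its minimal period. A closed orbit is \emph{nondegenerate} if no eigenvalue of its linearized return map is a root of unity, and $\alpha$ is nondegenerate if all its closed orbits are.

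\item\label{it:basic} Let $\beta$ be a closed two-form with $\iota_R\beta=0$. For all large $C$, the form $\beta+C\dd\alpha$ is nondegenerate on $\ker\alpha$, with the same orientation as $\dd\alpha$, and its kernel is spanned by $R$. Hence it is a Hamiltonian structure in the class $[\beta]$, stabilized by $\alpha$.

\item\label{it:torus} We fix a principal bundle $P\to M$ with group $\TT=U(1)^b$, $b\geq1$, whose $b$ Chern classes span $H^2(M;\R)$. The generators of the action are $\partial_1,\ldots,\partial_b$. Functions and forms on $M$ are identified with their pullbacks to $P$.

A function $s:P\to\C$ has \emph{weight} $a$ if $s(x\cdot t)=t_a\,s(x)$. Such functions are the sections of a Hermitian line bundle $L_a$ over $M$. A \emph{connection of weight} $a$ is a $\TT$-invariant real one-form $A$ with $A(\partial_{a'})=\delta_{aa'}$. For example, $\dd\arg s$ is one on the set where $s\neq0$. If $A_a$ is a connection of weight $a$ on $P$ for each $a$, then $\dd A_1,\ldots,\dd A_b$ are closed two-forms on $M$ whose classes span $H^2(M;\R)$.

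\item\label{it:flex} We use the following three results.
\begin{enumerate}[(a)]
\item (Gray) The kernels of two contact forms on $M$ which are joined by a path of contact forms differ by a diffeomorphism isotopic to the identity.
\item (\cite{BEM}) Every pair of a one-form $\lambda$ and a two-form $\omega$ with $\lambda\wedge\omega^n>0$ is homotopic, through such pairs, to $(\alpha,\dd\alpha)$ for some contact form $\alpha$.
\item (\cite{McDuff}, see also \cite{EM,CV}) If two cohomologous Hamiltonian structures on $M$ are homotopic through two-forms of rank $2n$, then they are homotopic through cohomologous Hamiltonian structures.
\end{enumerate}

\item\label{it:IMP} We also use the contact version of Donaldson's transversality theorem \cite{Donaldson}. Let $\alpha$ be a contact form, choose a complex structure on $\xi=\ker\alpha$ compatible with $\dd\alpha$, and let $g$ be the associated metric. Let $\Lambda$ be the trivial line bundle with the connection $\dd-\ii\alpha$, and let $E$ be a Hermitian bundle with connection. Sections of $E\otimes\Lambda^k$ are measured in the metric $kg$. A sequence of sections $s^{(k)}$ is \emph{asymptotically holomorphic} if it is bounded in $C^2$, and the complex antilinear part of $\nabla s^{(k)}|_\xi$ is $O(k^{-1/2})$ in $C^1$. A section $s$ is \emph{$\eta$-transverse} if, wherever $|s|<\eta$, the map $\nabla s|_\xi$ has a right inverse of norm at most $\eta^{-1}$.

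The transversality theorem of Ibort, Mart\'inez Torres and Presas \cite{IMP} states the following. If $\operatorname{rank}E\leq n$, then for each $\epsilon>0$ and each asymptotically holomorphic sequence, there are $\eta>0$ and another asymptotically holomorphic sequence, $\epsilon$-close to the first in $C^1$, which is $\eta$-transverse for all large $k$.

\item\label{it:generic} Let $\gamma$ be a contact form on a closed manifold $B$. Let $V\subset B$ be a closed, Reeb-invariant set whose boundary contains no closed orbit, and let $S\subset\R$ be countable. Then there is a function $u$, vanishing to infinite order on $V$, such that all closed Reeb orbits of $e^u\gamma$ in $B\setminus V$ are nondegenerate and have period outside $S$.

Indeed, for each $N$, the orbits in $B\setminus V$ of period at most $N$ stay away from $\partial V$, by compactness. The condition that they be nondegenerate holds for a residual set of $u$ \cite[Appendix]{ABW}, and then they are finite in number. The period of each can be moved by adding to $u$ a small constant near that orbit. So for each $N$ and each $\ell\in S$, the set of $u$ for which no such orbit has period $\ell$ is open and dense, and Baire's theorem applies.
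\end{enumerate}

\section{Contact divisors}\label{sec:divisors}

A typical Reeb flow has no interesting basic classes:

\begin{example}
Let $\dim M=3$ and suppose that $R$ has a dense orbit. A closed two-form $\beta$ with $\iota_R\beta=0$ equals $h\,\dd\alpha$ for an $R$-invariant function $h$. So $h$ is constant and $\beta$ is exact.
\end{example}

We will therefore need Reeb flows with many invariant submanifolds, and we begin by choosing these submanifolds.

\subsection*{Adapted forms}

Put $\NN:=\{1,\ldots,b\}\times\{0,\ldots,n\}$. The \emph{weight} of an index $j=(a,k)$ is $a(j):=a$, and indices of equal weight are ordered by $k$. A \emph{system} is a family $(s_j)_{j\in\NN}$ of functions on $P$, where $s_j$ has weight $a(j)$. For $I\subset\NN$, we write
\[
B_I\subset M \ \text{ for the common zero set of the } s_j,\ j\in I,\qquad P_I:=P|_{B_I}.
\]
Thus $B_\emptyset=M$, and we abbreviate $B_j:=B_{\{j\}}$. We also put
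\[
B_I':=\bigcup_{j\notin I}B_{I\cup\{j\}},\qquad B_I^\circ:=B_I\setminus B_I'.
\]
Along $P_j$, the form $\sigma_j:=\frac{\ii}{2}\dd s_j\wedge\dd\bar s_j$ is horizontal and $\TT$-invariant, so it is a section of $\wedge^2T^*M|_{B_j}$. Along $B_I$ we put $\sigma_I:=\bigwedge_{j\in I}\sigma_j$.

\begin{definition}
A contact form $\alpha$ and a system are {\bf adapted} to each other if $B_I=\emptyset$ for $|I|>n$, and if, for $|I|\leq n$,
\begin{equation}\label{eq:adapted}
\alpha\wedge(\dd\alpha)^{n-|I|}\wedge\sigma_I>0\quad\text{along } B_I .
\end{equation}
\end{definition}

In this case $s_I:=(s_j)_{j\in I}$ is a submersion along $P_I$. So $B_I$ is a closed submanifold of codimension $2|I|$, and $\alpha$ restricts to a contact form $\alpha_I$ on it. We denote the Reeb field of $\alpha_I$ by $R_I$. Adaptedness is preserved if we multiply $\alpha$ by a positive function, or the $s_j$ by nowhere vanishing functions on $M$. It is also preserved if we pull $\alpha$ back by an isotopy which maps each $B_j$ to itself.

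\begin{proposition}[Existence of divisors]\label{prop:divisors}
Every contact form on $M$ is adapted to some system.
\end{proposition}

\begin{proof}
Start with the zero sections $s_j^{(k)}$ of $L_{a(j)}\otimes\Lambda^k$. Run through the finitely many sets $I$ with $1\leq|I|\leq n$, applying \S\ref{it:IMP} to $s_I^{(k)}$ each time. A perturbation of $C^1$-size less than $\eta/2$ turns an $\eta$-transverse section into an $\eta/2$-transverse one. So, if each perturbation is small compared with the constants obtained before it, all the $s^{(k)}_I$ end up $\eta$-transverse for a common $\eta>0$.

Along the zero set of $s_I^{(k)}$, the map $\nabla s^{(k)}_I|_\xi$ is then within $O(k^{-1/2})$ of a complex linear surjection which is bounded and has a bounded right inverse. The left side of \eqref{eq:adapted} depends only on the restriction of $\sigma_I$ to $\xi$, and it is positive for complex linear surjections. Hence \eqref{eq:adapted} holds for large $k$. Fix such a $k$. Since $\Lambda$ is trivial, the $s_j^{(k)}$ form a system.

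The inequalities \eqref{eq:adapted} are $C^1$-open conditions on the system. As $2n+2>\dim M$, a small generic perturbation makes $B_I$ empty for $|I|=n+1$.
\end{proof}

\subsection*{Tubes}

The next lemma is a version, for normal crossings, of the control data of Thom and Mather \cite{Mather}.

\begin{lemma}[Compatible tubes]\label{lem:tubes}
Consider a system adapted to some contact form. After multiplying the $s_j$ by nowhere vanishing functions, there are $\TT$-equivariant retractions $p_I$ from neighborhoods of $P_I$ onto $P_I$ such that, near $P_I$,
\begin{itemize}
\item[(T1)] $s_j\circ p_I=s_j$ for $j\notin I$;
\item[(T2)] $p_I\circ p_{K}=p_I$ for $K\subset I$.
\end{itemize}
\end{lemma}

For any retraction $p_I$, the map $(p_I,s_I)$ identifies a neighborhood of $P_I$ with a neighborhood of $P_I\times\{0\}$ in $P_I\times\C^I$. We call these the \emph{$I$-coordinates}, and write $z_j=s_j$ for $j\in I$. By (T1) and (T2), for $K\subset I$ the map $p_K$ is given in the $I$-coordinates by setting $z_j=0$ for $j\in K$. The retraction onto $B_I$ induced by $p_I$ is also denoted by $p_I$.

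\begin{proof}
Put $p_\emptyset:=\mathrm{id}$, and treat the nonempty sets $I$ in order of decreasing size. Near $P_J$, for $J\supsetneq I$, define $p_I$ in the $J$-coordinates by setting $z_j=0$ for $j\in I$. Near $P_J\cap P_{J'}=P_{J\cup J'}$, the definitions given by $J$ and by $J'$ both agree with the one given by $J\cup J'$. So $p_I$ is well defined near $P|_{B_I'}$. There it satisfies $p_J\circ p_I=p_J$ near $P_J$. It also satisfies (T1): for $j\in J\setminus I$ by definition, and for $j\notin J$ because $s_j=s_j\circ p_J$. Extend $p_I$ to an equivariant retraction near $P_I$.

Let $j\notin I$. Near $B_I$ we have $s_j\circ p_I=e^{h}s_j$, for a small function $h$ on $M$ which vanishes on $B_I$ and near $B_I'$. Replace $s_j$ by $e^{\chi h}s_j$, where $\chi$ is a cutoff function equal to $1$ near $B_I$. This gives (T1). If the support of $\chi$ is close enough to $B_I$, then nothing changes near the $B_{j'}$ with $j'\notin I$. Every stratum treated earlier lies in one of these.
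\end{proof}

From now on we fix a system and tubes as in Lemma \ref{lem:tubes}, and pairwise distinct real numbers $c_j$, $j\in\NN$. We only consider sets $I$ with $B_I\neq\emptyset$; statements about other sets are vacuous.

\section{Controlled contact forms}\label{sec:controlled}

Since $|I|\leq n$, each weight occurs in $\NN\setminus I$. Let $F(I)$ be the set consisting of the first index of each weight in $\NN\setminus I$. Note that
\begin{equation}\label{eq:first}
I\subset J\quad\Longrightarrow\quad F(I)\subset J\cup F(J).
\end{equation}

\begin{definition}
An adapted contact form $\alpha$ is {\bf controlled along} $B_I$ if, near $B_I$, its Reeb field has a $\TT$-invariant lift $X$ to $P$ such that:
\begin{itemize}
\item[(C1)] $X$ is tangent to $P_I$ and $p_I$-related to $X|_{P_I}$;
\item[(C2)] $Xs_j=\ii c_js_j$ for $j\in I$;
\item[(C3)] $X(\arg s_j)=c_j$ for $j\in F(I)$, wherever $s_j\neq0$;
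\item[(C4)] for $j\in I$, the form $\alpha$ vanishes on the $z_j$-coordinate planes at all points with $z_j=0$.
\end{itemize}
\end{definition}

In the $I$-coordinates, with $\theta_j=\arg z_j$, conditions (C1) and (C2) say that
\begin{equation}\label{eq:linear}
X=X|_{P_I}+\sum_{j\in I}c_j\frac{\partial}{\partial\theta_j}.
\end{equation}
The forms $\dd\arg s_j$, $j\in F(I)$, make up a principal connection over a dense open set. So (C3) determines the lift $X$ uniquely.

Suppose that $\alpha$ is controlled along $B_J$ and that $I\subset J$. By \eqref{eq:first} and \eqref{eq:linear}, the conditions (C1)--(C4) for $I$ then hold near $B_J$, with the same lift. By uniqueness, if $\alpha$ is controlled along $B_J$ for all $J\supsetneq I$, the corresponding lifts fit together to one lift $X$ near $B_I'$.

\subsection*{Invariant connections}

\begin{proposition}[Connection criterion]\label{prop:connection}
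Let $\alpha$ be adapted, and controlled along $B_J$ for all $J\supsetneq I$.
\begin{enumerate}[i)]
\item $R_I$ has a $\TT$-invariant lift $X_I$ to $P_I$ which satisfies {\rm(C3)}, and which equals $X$ near $B_I'$.
\item For each weight $a$, there is a connection $A_a$ of weight $a$ on $P_I$ such that
\[
A_a(X_I)=0,\qquad \Lie_{X_I}A_a=0 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Near $B_I'$, the Reeb field of $\alpha$ is tangent to $B_I$, so it restricts to $R_I$. Over $B_I^\circ$, the functions $s_j$ with $j\in F(I)$ have no zeros, and (C3) defines a lift of $R_I$. Near $B_I'$ this lift agrees with $X$, which also satisfies (C3). This proves i).

For ii), we work inside $B_I$. Let $j_1<\ldots<j_m$ be the indices of weight $a$ which are not in $I$, and put $J_r:=I\cup\{j_1,\ldots,j_r\}$. We construct an $X_I$-invariant connection of weight $a$ near $B_{J_r}$, by descending induction on $r$. For $r=m$ there is nothing to do, because $|J_m|>n$.

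Let $1\leq r\leq m$, put $s:=s_{j_r}$, and let $A'$ be an invariant connection over a neighborhood $U$ of $B_{J_r}$. By (C2), we may assume that $|s|^2$ is invariant on $U$. Since $j_r\in F(J_{r-1})$, the function $X_I(\arg s)$ is constant on $W\setminus\{s=0\}$, for some neighborhood $W$ of $B_{J_{r-1}}$. This is i) if $r=1$, and (C3) otherwise. So $\dd\arg s$ is invariant there. By compactness, after shrinking $W$ there is $\delta>0$ with $W\cap\{|s|^2\leq\delta\}\subset U$. Let $\chi$ be supported in $[0,\delta)$ and equal to $1$ near $0$. Then
\[
\chi(|s|^2)\,A'+\big(1-\chi(|s|^2)\big)\,\dd\arg s
\]
is an invariant connection over $W$.

At $r=0$ we obtain an invariant connection $A$ on all of $P_I$. The function $A(X_I)$ is invariant under $\TT$ and under $X_I$, so $A_a:=A-A(X_I)\,\alpha_I$ has the required properties.
\end{proof}

\subsection*{Closed orbits}

If $\alpha$ is controlled along $B_J$ for all $J\supset K$, then $B_K^\circ$ is invariant under the Reeb flow. We call a closed orbit of $R_K$ in $B_K^\circ$ \emph{generic} if it is nondegenerate for $\alpha_K$, and its period $\ell$ satisfies
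\[
\ell\,(c_j-c_{j'})\notin2\pi\Q\qquad\text{for all } j\neq j'.
\]

\begin{lemma}\label{lem:orbits}
Let $\alpha$ be adapted, and controlled along $B_J$ for all $J\supsetneq I$. Assume that all closed orbits in $B_I'$ are generic. Then:
\begin{enumerate}[i)]
\item all closed orbits in $B_I'$ are nondegenerate for $\alpha$;
\item for small $\delta>0$, the set
\[
V:=B_I\cap\bigcup_{j\notin I}\{|s_j|^2\leq\delta\}
\]
is $R_I$-invariant, and $V\setminus B_I'$ contains no closed orbit of $R_I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a closed orbit of period $\ell$ in $B_K^\circ$, where $K\supsetneq I$. For $j\in K$, let $f(j)\in F(K)$ be the index with the same weight as $j$. Near the orbit, the functions
\[
w_j:=s_j\,\bar s_{f(j)}/|s_{f(j)}|,\qquad j\in K,
\]
descend to $M$, and together with $p_K$ they identify a neighborhood of the orbit with an open set in $B_K\times\C^K$. By (C1)--(C3), the Reeb flow is the product of the flow of $R_K$ with rotations of the $w_j$ at the speeds $c_j-c_{f(j)}$. The angles $\ell(c_j-c_{f(j)})$ are irrational multiples of $2\pi$, which proves i).

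For small $\delta$ and $j\notin I$, the set $B_I\cap\{|s_j|^2\leq\delta\}$ lies in the neighborhood of $B_J$, $J:=I\cup\{j\}$, on which (C1)--(C3) hold. So it is invariant. Suppose that it contains a closed orbit $\Gamma$ on which $s_j\neq0$. Then $p_J(\Gamma)$ is a closed orbit, which lies in $B_K^\circ$ for some $K\supset J$. If $\ell$ is its period, then $\Gamma$ has period $m\ell$ for an integer $m\geq1$. Let $f\in F(K)$ have the same weight as $j$. By (T1) we have $s_f=s_f\circ p_J$. Hence, over $\Gamma$, the function $s_f$ has no zeros, and $X(\arg s_f)=c_f$. So the argument of $s_j/s_f$ increases by $m\ell(c_j-c_f)$ along $\Gamma$. This number is not in $2\pi\mathbb{Z}$, which is a contradiction.
\end{proof}

\section{Reeb flows with basic second cohomology}\label{sec:main}

\begin{maintheorem}
Let $M$ be a closed oriented manifold of dimension $2n+1\geq3$.
\begin{enumerate}[i)]
\item For every contact form $\alpha_0$ on $M$, there is a nondegenerate contact form $\alpha$, a positive multiple of $\alpha_0$, such that every class in $H^2(M;\R)$ contains a form $\beta$ with $\iota_R\beta=0$, where $R$ is the Reeb field of $\alpha$.
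\item Every Hamiltonian structure on $M$ is homotopic, through cohomologous Hamiltonian structures, to a stable one of the form $\beta+C\dd\alpha$, with $\alpha$ and $\beta$ as in i) for a suitable $\alpha_0$.
\end{enumerate}
\end{maintheorem}

The inductive step is the proposition below. The divisors $B_j$ need not be orthogonal for $\dd\alpha$, so we will have to deform the contact structure. We do this by inflating the normal directions, as is done for symplectic divisors in \cite{McLean,FMZ}. The final cutoff is a case of Gromov's local flexibility lemma \cite{Gromov,BH}.

\begin{proposition}[Extension of control]\label{prop:extension}
Let $I\neq\emptyset$, and let $\alpha$ be adapted, and controlled along $B_J$ for all $J\supsetneq I$. Then $\alpha$ is joined to a form which is controlled along $B_I$ by a path of adapted contact forms. All forms in the path restrict to $\alpha_I$ on $B_I$, and agree with $\alpha$ near $\bigcup_{j\notin I}B_j$.
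\end{proposition}

\begin{proof}
Let $X_I$ and $A_a$ be given by Proposition \ref{prop:connection}. We work in the $I$-coordinates, and we pull back $\alpha_I$ and the $A_a$ by $p_I$ without changing the notation. The vector field
\[
\widehat X:=X_I+\sum_{j\in I}c_j\frac{\partial}{\partial\theta_j}
\]
is $\TT$-invariant, and projects to a vector field $\widehat R$ near $B_I$. It satisfies (C1) and (C2) by definition, and (C3) because of (T1). Near $B_I'$, it is the lift $X$ of the Reeb field of $\alpha$. We must make $\widehat R$ the Reeb field near all of $B_I$, and arrange (C4).

\smallskip
\noindent\emph{Step 1: making the fibres of $p_I$ tangent to $\ker\alpha$.} Along $B_I$, the form $\alpha-\alpha_I$ vanishes on $TB_I$. So it equals $\dd h$ along $B_I$, for a unique $\TT$-invariant function $h$ which is real linear in $z$. By (C4), $h=0$ near $B_I'$. Cut off the vector field $-h\widehat R$ outside a small neighborhood of $B_I$, and let $\psi_\tau$ be its flow. This flow fixes $B_I$ pointwise, preserves $B_j$ for $j\in I$, and is the identity near $B_j$ for $j\notin I$. Since $\dd h(R_I)=0$, its differential along $B_I$ is
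\[
v\mapsto v-\tau\,\dd h(v)R_I .
\]
The forms $\psi_\tau^*\alpha$ are adapted. Replacing $\alpha$ by $\psi_1^*\alpha$, we may assume that
\begin{equation}\label{eq:zerojet}
\alpha=\alpha_I\quad\text{as sections of } T^*M|_{B_I}.
\end{equation}

\smallskip
\noindent\emph{Step 2: the model.} Put
\[
\mu:=\sum_{j\in I}\Big(\operatorname{Im}(\bar z_j\,\dd z_j)-|z_j|^2\big(A_{a(j)}+c_j\alpha_I\big)\Big).
\]
This form is $\TT$-invariant and horizontal, so it descends to $M$. By Proposition \ref{prop:connection} ii), $\mu(\widehat R)=0$ and $\Lie_{\widehat R}\mu=0$. Along $B_I$ we have $\mu=0$ and $\dd\mu=2\sigma$, where $\sigma:=\sum_{j\in I}\sigma_j$.

Next, let $\chi$ take values in $[0,1]$, be supported in $[0,\delta)$, and equal $1$ near $0$. Define
\[
\varphi:=\prod_{j\notin I}\big(1-\chi(|s_j|^2)\big).
\]
This function vanishes near $B_I'$. If $\delta$ is small then, near $B_I$, the set where $\varphi\neq1$ lies in the region where $\widehat R$ is the Reeb field of $\alpha$ and (C4) holds. Moreover, $\varphi$ is $\widehat R$-invariant near $B_I$, by (C2) for the sets $I\cup\{j\}$. For a constant $t>0$, put
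\[
\alpha':=(1-\varphi)\,\alpha+\varphi\,(\alpha_I+t\mu).
\]
Near $B_I$, this form is $\widehat R$-invariant, takes the value $1$ on $\widehat R$, and satisfies (C4). So an adapted contact form which equals $\alpha'$ near $B_I$ is controlled along $B_I$.

\smallskip
\noindent\emph{Step 3: a local path from $\alpha$ to $\alpha'$.} Consider the two consecutive paths
\[
\alpha+\tau t\varphi\mu,\qquad \alpha+t\varphi\mu+\tau\varphi(\alpha_I-\alpha),\qquad 0\leq\tau\leq1 .
\]
By \eqref{eq:zerojet}, all these forms equal $\alpha$ along $B_I$. They also equal $\alpha$ near $B_I'$. Along $B_I$, their differentials are
\[
\dd\alpha+u\sigma+v\kappa,\qquad \kappa:=\dd\alpha_I-\dd\alpha,
\]
where $(u,v)=(2\tau t\varphi,0)$ on the first path, and $(u,v)=(2t\varphi,\tau\varphi)$ on the second. We claim that, for large $t$ and every $K\subset I$, the form
\[
Q_K(u,v):=\alpha\wedge(\dd\alpha+u\sigma+v\kappa)^{n-|K|}\wedge\sigma_K
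\]
is positive along $B_I$ on both paths.

Since $\sigma_j\wedge\sigma_j=0$, we have
\[
Q_K(u,0)=\sum_{K\subset K'\subset I}\frac{(n-|K|)!}{(n-|K'|)!}\,u^{|K'|-|K|}\;\alpha\wedge(\dd\alpha)^{n-|K'|}\wedge\sigma_{K'} .
\]
By \eqref{eq:adapted}, this is positive for all $u\geq0$, which takes care of the first path.

For general $v$, the form $Q_K(u,v)$ is a polynomial in $u$ of degree $|I|-|K|$. Its leading coefficient is a positive multiple of
\[
\alpha\wedge(\dd\alpha+v\kappa)^{n-|I|}\wedge\sigma_I=\alpha\wedge(\dd\alpha)^{n-|I|}\wedge\sigma_I>0,
\]
where the equality holds because $\kappa$ vanishes on $TB_I$. By compactness, there is $u_0>0$ such that $Q_K(u,v)>0$ for $u\geq u_0$ and $0\leq v\leq1$. Again by compactness, there is $v_0>0$ such that $Q_K(u,v)>0$ for $0\leq u\leq u_0$ and $0\leq v\leq v_0$. On the second path, $v\leq u/2t$. So the claim holds as soon as $t\geq u_0/2v_0$, and we fix such a $t$.

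\smallskip
\noindent\emph{Step 4: cutting off.} Concatenate the two paths to a smooth path $\gamma_\tau$, $0\leq\tau\leq1$, from $\alpha$ to $\alpha'$. Choose $r_0>0$ so small that the following hold on the tube $\{|z|\leq r_0\}$:
\begin{itemize}
\item all $\gamma_\tau$ satisfy the inequalities \eqref{eq:adapted} for the sets $K\subset I$, including $K=\emptyset$; this is possible by Step 3;
\item $\gamma_\tau=\alpha$ near $B_j$ for $j\notin I$, so the remaining inequalities hold too.
\end{itemize}
Since $\gamma_\tau$ is independent of $\tau$ along $B_I$, we have $|\partial_\tau\gamma_\tau|\leq C_0|z|$ for a constant $C_0$. For each $\epsilon>0$, there is a function $\rho:[0,r_0]\to[0,1]$ which equals $1$ near $0$, vanishes near $r_0$, and satisfies $|\rho'(r)|\leq\epsilon/r$; this is because $1/r$ is not integrable at $0$. Define $\widetilde\gamma_\tau$ to be $\alpha$ outside the tube, and
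\[
(\widetilde\gamma_\tau)_x:=\big(\gamma_{\tau\rho(|z(x)|)}\big)_x
\]
inside it. At each point $x$, the form $\dd\widetilde\gamma_\tau$ differs from $\dd\gamma_{\tau'}$, for the constant $\tau'=\tau\rho(|z(x)|)$, by a term bounded by a fixed multiple of $|\rho'(|z|)|\,|z|\leq\epsilon$. For small $\epsilon$, the $\widetilde\gamma_\tau$ are therefore adapted contact forms. We have $\widetilde\gamma_0=\alpha$, and $\widetilde\gamma_1=\alpha'$ near $B_I$. By Step 2, this proves the proposition.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
i) By Proposition \ref{prop:divisors} and Lemma \ref{lem:tubes}, we may assume that $\alpha:=\alpha_0$ is adapted to our system. We go through the sets $I$ in order of decreasing size, ending with $I=\emptyset$, and modify $\alpha$ through adapted contact forms. We arrange that, after the turn of $I$, all closed orbits in $B_I$ are generic and, if $I\neq\emptyset$, the form is controlled along $B_I$.

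At the turn of $I$, the hypotheses of Lemma \ref{lem:orbits} hold. So \S\ref{it:generic} applies to $\alpha_I$, with $V$ as in that lemma and
\[
S:=\{2\pi q/(c_j-c_{j'})\ |\ q\in\Q,\ j\neq j'\}.
\]
It gives a function $u$ on $B_I$, supported in $B_I^\circ$, such that all closed orbits of $e^u\alpha_I$ in $B_I^\circ$ are generic. Extend $u$ to a function on $M$ which vanishes near $\bigcup_{j\notin I}B_j$, and replace $\alpha$ by $e^u\alpha$. If $I\neq\emptyset$, apply Proposition \ref{prop:extension} next; this does not change $\alpha_I$. Neither operation changes $\alpha$ near a stratum treated earlier, because each such stratum lies in some $B_j$ with $j\notin I$.

At the end, $\alpha$ is controlled along all $B_J$ with $J\neq\emptyset$. The closed orbits in $B_\emptyset^\circ$ are nondegenerate by construction, and the others are so by Lemma \ref{lem:orbits} i). Proposition \ref{prop:connection}, for $I=\emptyset$, gives a lift $X$ of the Reeb field $R$ to $P$, and connections $A_a$ with
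\[
\iota_X\dd A_a=\Lie_XA_a-\dd\big(A_a(X)\big)=0 .
\]
So the closed two-forms $\dd A_1,\ldots,\dd A_b$ on $M$ are basic for $R$. By \S\ref{it:torus}, their linear combinations represent all of $H^2(M;\R)$.

Finally, $\alpha$ is joined to $\alpha_0$ by a path of contact forms. By \S\ref{it:flex} (a), the pullback of $\alpha$ by some diffeomorphism is a positive multiple of $\alpha_0$, and it has the same properties as $\alpha$.

ii) Let $\omega_0$ be a Hamiltonian structure, and choose $\lambda_0$ with $\lambda_0\wedge\omega_0^n>0$. By \S\ref{it:flex} (b), there is a contact form $\alpha_0$ such that $\omega_0$ and $\dd\alpha_0$ are homotopic through two-forms of rank $2n$. Let $\alpha$ be given by i), and let $\beta$ be a basic representative of $[\omega_0]$. For large $C$, the form $\omega_1:=\beta+C\dd\alpha$ is a Hamiltonian structure stabilized by $\alpha$ (\S\ref{it:basic}). The forms $\tau\beta+C\dd\alpha$, $0\leq\tau\leq1$, have rank $2n$, and $C\alpha$ is joined to $\alpha_0$ through contact forms. So $\omega_1$ and $\omega_0$ are cohomologous, and homotopic through forms of rank $2n$. We conclude by \S\ref{it:flex} (c).
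\end{proof}

\section{Application: Weak fillings and stable fillings}\label{sec:fillings}

Let $(W,\Omega)$ be a compact symplectic manifold with oriented boundary $M$. Let $\Omega_M$ be the pullback of $\Omega$ to $M$, and let $\xi=\ker\alpha$ be a contact structure on $M$. The next definition follows \cite{MNW} and \cite{LW}.

\begin{definition}
$(W,\Omega)$ is a {\bf weak filling} of $(M,\xi)$ if $\alpha\wedge(\Omega_M+t\,\dd\alpha)^n>0$ for all $t\geq0$; this does not depend on the choice of $\alpha$. It is a {\bf stable filling} if, for some choice of $\alpha$, the form $\Omega_M$ is stabilized by $\alpha$, and some complex structure on $\xi$ is tamed by both $\Omega_M$ and $\dd\alpha$.
\end{definition}

\begin{theorem*}[Weak fillings are stable]
For every closed cooriented contact manifold $(M,\xi)$, there is a nondegenerate contact form $\alpha$ with the following property. If $(W,\Omega)$ is any weak filling of $(M,\xi)$, then, for some $C>0$, the form $\Omega$ extends to a symplectic form on $W\cup_M([0,C]\times M)$ which makes this manifold a stable filling of $(M,\xi)$, with stabilizing form $\alpha$.
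\end{theorem*}

\begin{proof}
Take $\alpha$ from the Main Theorem; the rest is the collar construction of \cite{MNW}. Choose a one-form $\gamma$ such that $\beta:=\Omega_M+\dd\gamma$ is basic. Since $\alpha\wedge\Omega_M^n>0$, the neighborhood theorem for hypersurfaces gives a collar $(-\epsilon,0]\times M$ in $W$ on which $\Omega=\Omega_M+\dd(t\alpha)$. Let $\chi:[0,C]\to[0,1]$ vanish on $[0,C/2]$, equal $1$ near $C$, and satisfy $|\chi'|\leq4/C$. Extend $\Omega$ by
\[
\widetilde\Omega:=\Omega_M+\dd\big(t\alpha+\chi(t)\gamma\big).
\]
Then
\[
\widetilde\Omega^{\,n+1}=(n+1)\,\dd t\wedge(\alpha+\chi'\gamma)\wedge(\Omega_M+\chi\,\dd\gamma+t\,\dd\alpha)^n .
\]
For $t\leq C/2$, this is positive because the filling is weak. For $t\geq C/2$, it equals
\[
(n+1)\,t^n\,\dd t\wedge\big(\alpha\wedge(\dd\alpha)^n+O(1/C)\big),
\]
which is positive for large $C$. The form induced on the new boundary is $\beta+C\dd\alpha$. For large $C$, it is stabilized by $\alpha$ (\S\ref{it:basic}), and it tames a given $\dd\alpha$-compatible complex structure on $\xi$.
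\end{proof}

\section{Further remarks}\label{sec:further}

\subsection*{Dimension three}

For $n=1$, the divisors $B_j$ are disjoint transverse links, and there are no crossings. A controlled form has an integrable Reeb flow near these links, and the forms $\dd A_a$ are supported in thin tubes around them. This is the picture behind the three-dimensional results of \cite{CV,NW}. In higher dimensions, the normal bundle of a divisor has curvature, which must itself be basic on the divisor. This is why we use $n+1$ sections of each line bundle, and why Proposition \ref{prop:connection} is needed on every stratum.

\subsection*{Other degrees}

Products of basic forms are basic. So, for the flow of the Main Theorem, the whole subalgebra of $H^*(M;\R)$ generated by $H^2(M;\R)$ is basic. The analogous statement in degree one is false. Let $M$ be a closed hyperbolic three-manifold, and suppose that a nonzero class in $H^1(M;\mathbb{Z})$ has a representative which vanishes on a Reeb field. This representative is the differential of a flow-invariant map $M\to S^1$. A regular level of that map is a union of tori, and it is not null-homologous. But every embedded torus in $M$ is compressible, hence null-homologous.

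\subsection*{Uniqueness}

In the terminology of \cite{CV}, the Main Theorem says that, in each cohomology class, the map from homotopy classes of stable Hamiltonian structures to homotopy classes of Hamiltonian structures is onto. We make no claim about its injectivity. The paths in Proposition \ref{prop:extension} stay among contact forms, but the homotopy supplied by \S\ref{it:flex} (c) need not consist of stable structures.

\begin{thebibliography}{99}
\bibitem{ABW} P.~Albers, B.~Bramham, C.~Wendl, \emph{On nonseparating contact hypersurfaces in symplectic 4-manifolds}, Algebr. Geom. Topol. 10 (2010), 697--737.
\bibitem{BH} C.~B\"ar, B.~Hanke, \emph{Local flexibility for open partial differential relations}, Comm. Pure Appl. Math. 75 (2022), 1377--1415.
\bibitem{BEM} M.~S.~Borman, Y.~Eliashberg, E.~Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015), 281--361.
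\bibitem{BEHWZ} F.~Bourgeois, Y.~Eliashberg, H.~Hofer, K.~Wysocki, E.~Zehnder, \emph{Compactness results in symplectic field theory}, Geom. Topol. 7 (2003), 799--888.
\bibitem{CG} R.~Cardona, F.~Gironella, \emph{Nondensity results in high-dimensional stable Hamiltonian topology}, J. Lond. Math. Soc. (2025).
\bibitem{CFP} K.~Cieliebak, U.~Frauenfelder, G.~P.~Paternain, \emph{Stability is not open}, Ann. Inst. Fourier 60 (2010), 2449--2459.
\bibitem{CV} K.~Cieliebak, E.~Volkov, \emph{First steps in stable Hamiltonian topology}, J. Eur. Math. Soc. 17 (2015), 321--404.
\bibitem{Donaldson} S.~K.~Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. 44 (1996), 666--705.
\bibitem{EM} Y.~Eliashberg, N.~Mishachev, \emph{Introduction to the $h$-principle}, Graduate Studies in Mathematics 48, Amer. Math. Soc., 2002.
\bibitem{FMZ} M.~Farajzadeh Tehrani, M.~McLean, A.~Zinger, \emph{Normal crossings singularities for symplectic topology}, Adv. Math. 339 (2018), 672--748.
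\bibitem{Gromov} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.
\bibitem{HZ} H.~Hofer, E.~Zehnder, \emph{Symplectic invariants and Hamiltonian dynamics}, Birkh\"auser, 1994.
\bibitem{IMP} A.~Ibort, D.~Mart\'inez Torres, F.~Presas, \emph{On the construction of contact submanifolds with prescribed topology}, J. Differential Geom. 56 (2000), 235--283.
\bibitem{LW} J.~Latschev, C.~Wendl, \emph{Algebraic torsion in contact manifolds}, with an appendix by M.~Hutchings, Geom. Funct. Anal. 21 (2011), 1144--1195.
\bibitem{MNW} P.~Massot, K.~Niederkr\"uger, C.~Wendl, \emph{Weak and strong fillability of higher dimensional contact manifolds}, Invent. Math. 192 (2013), 287--373.
\bibitem{Mather} J.~Mather, \emph{Notes on topological stability}, Bull. Amer. Math. Soc. 49 (2012), 475--506.
\bibitem{McDuff} D.~McDuff, \emph{Applications of convex integration to symplectic and contact geometry}, Ann. Inst. Fourier 37 (1987), 107--133.
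\bibitem{McLean} M.~McLean, \emph{The growth rate of symplectic homology and affine varieties}, Geom. Funct. Anal. 22 (2012), 369--442.
\bibitem{NW} K.~Niederkr\"uger, C.~Wendl, \emph{Weak symplectic fillings and holomorphic curves}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011), 801--853.
\bibitem{Opshtein} E.~Opshtein, \emph{Singular polarizations and ellipsoid packings}, Int. Math. Res. Not. (2013), 2568--2600.
\end{thebibliography}
\end{document}
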